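\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\Aff{\mathbb{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and conventions}
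\newtheorem*{outline}{Outline of the paper}

\title{The minimalist conjecture for Galois extensions of $\FF_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The minimalist conjecture predicts that the $L$-functions attached to a typical Galois extension vanish at the central point only as much as their root numbers demand. We prove it for $G$-extensions of $\FF_q(t)$ split at infinity, for every finite group $G$ of order prime to $q$, in the limit where first the conductor and then $q$ tends to infinity. We treat Artin $L$-functions and Artin twists of non-isotrivial elliptic curves, and we determine the analytic rank itself. The exceptional extensions lie in the image of a decorated Hurwitz space, and we show that the rational points of this space cluster in too few fibres for the image to be large.
\end{abstract}

\maketitle

\section{Introduction}

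Let $L/K$ be a Galois extension of global fields with group $G$, and let $\rho$ be a non-trivial irreducible complex representation of $G$. If $\rho$ is symplectic and its root number $w(\rho)$ is $-1$, then the functional equation forces $L(\rho,s)$ to vanish at $s=1/2$. We say that $L/K$ is \emph{minimal} if there is no other vanishing, that is, if for every such $\rho$
\begin{equation}\label{eq:artin}
\ord_{s=1/2}L(\rho,s)=\begin{cases}1&\text{if $\rho$ is symplectic and $w(\rho)=-1$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Given an abelian variety $A/K$, we say that $L/K$ is \emph{$A$-minimal} if for every such $\rho$
\begin{equation}\label{eq:twist}
\ord_{s=1}L(A,\rho,s)=\begin{cases}1&\text{if $\rho$ is orthogonal and $w(A,\rho)=-1$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
The left-hand side of \eqref{eq:twist} conjecturally equals the multiplicity of $\rho$ in $A(L)\otimes\CC$. Over function fields it is known to be an upper bound for it.

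A conjecture attributed to Serre predicts that every Galois extension of $\QQ$ is minimal; see \cite[\S8.24]{Goss}. The minimalist conjecture for twists predicts that, for an elliptic curve $A$, almost all $G$-extensions are $A$-minimal; see \cite{CKD}. For $|G|=2$ these statements go back to Chowla and Goldfeld. Over $\FF_q(t)$, Li \cite{Li} found infinitely many quadratic extensions that are not minimal, so there both predictions have to be read statistically.

Most of what is known over function fields concerns cyclic groups. Analytic methods give a positive proportion of non-vanishing, for instance for quadratic \cite{BF} and cubic \cite{DFL} characters. Katz \cite{Katz} studied twists in the limit $q\to\infty$ with the degree of the conductor fixed. The opposite order of limits is closer to the situation over number fields, and is harder, because it requires estimates that are uniform in the conductor. In this order, Ellenberg, Li and Shusterman \cite{ELS} proved that almost all quadratic extensions are minimal; see also Kim \cite{Kim} for superelliptic curves. Ellenberg and Landesman \cite{EL} proved the version of \eqref{eq:twist} for quadratic twists in which the order of vanishing is replaced by an $\ell^\infty$-Selmer rank.

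In this paper we prove both predictions, in the latter order of limits, for all finite groups. Let $G\neq1$, and let $\cE_q(G,n)$ be the set of isomorphism classes of $G$-extensions of $\FF_q(t)$ that are completely split at $\infty$, with a chosen place above $\infty$, and whose ramified places have total degree at most $n$. For a property $\mathcal P$ of such extensions, put
\[
\delta_q(\mathcal P)=\limsup_{n\to\infty}\frac{|\{L\in\cE_q(G,n): L\text{ has }\mathcal P\}|}{|\cE_q(G,n)|}.
\]

\begin{theorem}\label{thm:artin}
Given $G$ and $\epsilon>0$, there is a $q_0$ such that for every prime power $q\geq q_0$ coprime to $|G|$,
\[\delta_q(L\text{ is not minimal})\leq\epsilon.\]
\end{theorem}

For the second theorem, consider abelian varieties $A/\FF_q(t)$ satisfying the following condition.
\begin{itemize}
\item[$(*)$] $A$ has good reduction at $\infty$, and for all large primes $\ell$ the action of the absolute Galois group of $\overline\FF_q(t)$ on $A[\ell]$ is tamely ramified and absolutely irreducible.
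\end{itemize}
By Igusa's theorem \cite{Igusa}, in characteristic at least $5$ every non-isotrivial elliptic curve with good reduction at $\infty$ satisfies $(*)$.

\begin{theorem}\label{thm:twist}
Let $q$ be coprime to $|G|$ and let $A/\FF_q(t)$ satisfy $(*)$. Write $\mathfrak n$ for its conductor and $A_m$ for its base change to $\FF_{q^m}(t)$. Given $\epsilon>0$, the following hold for all sufficiently large $m$.
\begin{enumerate}
\item We have $\delta_{q^m}(L\text{ is not $A_m$-minimal})\leq\epsilon$.
\item Let $\rho$ be a non-trivial irreducible orthogonal representation. If $\det\rho\neq1$ and the divisor $\mathfrak n$ is not divisible by $2$, then for each sign
\[\delta_{q^m}\big(w(A_m,\rho)=\pm1\big)\leq\tfrac12+\epsilon.\]
Otherwise, $\delta_{q^m}\big(w(A_m,\rho)\neq w(A_m)^{\dim\rho}\big)\leq\epsilon$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The constant field is fixed while $n\to\infty$, but its size depends on $\epsilon$. We do not prove that the exceptions have density zero for any single $q$.
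\item The estimates are proved on one component of a Hurwitz space at a time (Theorem~\ref{thm:bound}). They therefore also apply to families with prescribed inertia classes, as long as every class that occurs does so sufficiently often.
\end{enumerate}
\end{remark}

All irreducible representations of $S_d$ are orthogonal, and the standard one has non-trivial determinant. The Artin formalism thus gives the following special case.

\begin{corollary}
Let $G=S_d$ with $d\geq 2$, let $q$ be a power of a prime $p>\max(d,3)$, and let $A/\FF_q(t)$ be an elliptic curve with good reduction at $\infty$ and multiplicative reduction at some place. Choose $L\in\cE_{q^m}(S_d,n)$ uniformly at random, and let $L_0=L^{S_{d-1}}$. As $n\to\infty$ and then $m\to\infty$, the probability that $\zeta_L(1/2)\neq0$ tends to $1$, and the analytic rank of $A$ over $L_0$ exceeds that over $\FF_{q^m}(t)$ by $0$ or by $1$, each with probability tending to $1/2$. Here the limit in $n$ may be taken to be the upper or the lower one.
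\end{corollary}

Each $L$-function above is the characteristic polynomial of Frobenius on a cohomology group. An unexpected zero forces the reduction of this group modulo an auxiliary prime $\ell$ to contain one of a few small Frobenius modules $S$. The exceptional extensions therefore lie in the image of a Hurwitz space decorated with an embedding of $S$. This reduction is the method of \cite{ELS}, and moments indexed by Frobenius modules appear in \cite{LT}. The decorated space can have many more rational points than the original one, but they come in clusters of size $|\Aut S|$. Clustering in the fibres of a decorated Hurwitz space is also used in \cite{DNTW}, for the Hasse norm principle. Allowing $S$ to be non-semisimple is what gives us the analytic rank in place of a Selmer rank.

Two things are needed to count points on the decorated space. The first is a bound on its Betti numbers that is uniform in $n$. The bad places of $A$ are branch points that do not move, and we use an Euler characteristic argument to reduce to the stability theorem of Landesman and Levy \cite{LL1}, in which all branch points move. (Stability in the presence of punctures is studied directly in \cite{EL,LL2}.) The second is the number of components. We obtain it from a Conway--Parker argument with fixed branch points, which requires no big monodromy theorem and so works for all $G$ and $\rho$.

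\begin{outline}
Section~\ref{sec:prelim} states the results on Hurwitz spaces that we use. In Section~\ref{sec:fail} we define the decorated spaces and relate them to central vanishing. Section~\ref{sec:count} estimates the number of points on each of their components, and Section~\ref{sec:comp} determines the components. The two theorems are proved in Section~\ref{sec:proof}.
\end{outline}

\begin{notation}
Throughout, $p$ is the characteristic of $\FF_q$ and does not divide $|G|$. Frobenius means geometric Frobenius. We write $\Conf_n(X)$ for the space of $n$-element subsets of a curve $X$, $B_n$ for the braid group, and $b_i$ for Betti numbers with coefficients of characteristic zero. Subscripts denote coinvariants.
\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Braid orbits}
Let $N$ be a finite group and $c\subset N\setminus\{1\}$ a union of conjugacy classes that generates $N$. The group $B_n$ acts on $c^n$. A standard generator and its inverse act on two adjacent entries by the \emph{Hurwitz moves}
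\begin{equation}\label{eq:moves}
(x,y)\mapsto(xyx^{-1},x),\qquad (x,y)\mapsto(y,y^{-1}xy).
\end{equation}
Let $U(N,c)$ be the group generated by symbols $[x]$, for $x\in c$, subject to $[x][y][x]^{-1}=[xyx^{-1}]$. The natural map $U(N,c)\to N$ is surjective with central kernel. The \emph{lifting invariant} of a tuple is $[x_1]\cdots[x_n]$, and it is constant on $B_n$-orbits. Counting the symbols from each conjugacy class defines the \emph{multiplicities} of a tuple or of an element of $U(N,c)$.

\begin{theorem}[Conway--Parker; see {\cite[Theorem~3.1]{Wood}}]\label{thm:CP}
There is an $R_0=R_0(N,c)$ with the following property. Every element of $\ker(U(N,c)\to N)$ whose multiplicities are all at least $R_0$ is the lifting invariant of exactly one braid orbit of tuples generating $N$.
\end{theorem}

\subsection{Homological stability}
Let $c_1,\dots,c_h$ be distinct conjugacy classes that generate $N$; here the trivial class is allowed. For $\nu\in\ZZ_{>0}^h$, let $\CHur_\nu$ be the covering space of $\Conf_{\sum\nu_j}(\CC)$ whose fibre consists of the generating tuples with $\nu_j$ entries in $c_j$.

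\begin{theorem}[Landesman--Levy {\cite[Theorem~1.4.1]{LL1}}]\label{thm:LL}
There are positive integers $I,J$, depending only on $N$, such that $H_i(\CHur_\nu,\ZZ)\cong H_i(\CHur_{\nu+e_j},\ZZ)$ whenever $\nu_j>Ii+J$.
\end{theorem}

To compute $H_i$ we may thus replace each $\nu_j$ by $\min(\nu_j,Ii+J+1)$. Since $\Conf_n(\CC)$ is homotopy equivalent to a complex with at most $2^n$ cells, we obtain
\begin{equation}\label{eq:betti}
b_i(\CHur_\nu)\leq(2|N|)^{h(Ii+J+1)}\qquad\text{for all $i$ and $\nu$.}
\end{equation}

\subsection{Hurwitz schemes}
Let $\Hur_n$ be the moduli scheme over $\ZZ[1/|G|]$ of geometrically connected $G$-covers of $\PP^1$ with $n$ branch points, unramified at $\infty$, with a marked point above $\infty$. It is finite \'etale over $\Conf_n(\Aff^1)$. Over $\CC$, its fibre is the set of tuples in $(G\setminus\{1\})^n$ that generate $G$ and have product $1$. See \cite[\S11]{LWZ}. We have
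\[\cE_q(G,n)=\bigsqcup_{n'\leq n}\Hur_{n'}(\FF_q).\]
After a choice of roots of unity, each geometric component has well-defined multiplicities. We call it \emph{$R$-large} if its non-zero multiplicities are all at least $R$.

Let $d$ be the number of orbits of $g\mapsto g^q$ on the non-trivial conjugacy classes of $G$. The multiplicities of a component defined over $\FF_q$ are constant on these orbits.

\begin{proposition}[{\cite[Proposition~12.7 and Corollary~12.9]{LWZ}}]\label{prop:LWZ}
For all large $n$ in some arithmetic progression, the number of geometric components of $\Hur_n\otimes\FF_q$ defined over $\FF_q$ is $\gg n^{d-1}$.
\end{proposition}

\section{Hurwitz spaces and central vanishing}\label{sec:fail}

We treat both theorems at once. In the setting of Theorem~\ref{thm:twist}, we write $q$ for $q^m$ from now on. Let $\ell\neq p$ be an odd prime with $\ell\equiv1\pmod{|G|}$. Define a weight $\omega$, a reduced finite subscheme $Z\subset\Aff^1$ and a lisse sheaf $\cF$ on $\PP^1\setminus Z$ as follows.
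\begin{itemize}
\item For Theorem~\ref{thm:artin}, take $\omega=0$, $Z=\emptyset$ and $\cF=\ZZ_\ell$.
\item For Theorem~\ref{thm:twist}, take $\omega=1$ and $\cF=T_\ell(A)(-1)$. Choose $Z$, independently of $m$, to have even degree and to contain the bad places of $A$. We require $\ell$ to be large enough for $(*)$, and prime to the degree of a fixed polarisation and to the orders of the geometric component groups of the N\'eron model.
\end{itemize}
Let $k=\deg Z$ and let $\Gamma$ be the geometric monodromy group of $\cF/\ell$. Neither depends on $q$.

Fix a non-trivial irreducible representation $\rho$ of $G$ and an embedding $\overline\QQ\subset\overline\QQ_\ell$. Then $\rho$ is realised on a $\ZZ_\ell$-lattice $V$, and $V/\ell$ is absolutely irreducible. It is self-dual exactly when $\rho$ is, and with the same sign. The $\FF_\ell[\Gamma\times G]$-module
\[M=(\cF/\ell)_\infty\otimes V/\ell\]
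is absolutely irreducible, and $M^G=M_G=0$.

Let $\Hur_n^\circ\subset\Hur_n$ be the open subscheme on which the branch locus $B$ avoids $Z$. A point $y\in\Hur_n^\circ$ turns $V$ into a lisse sheaf on $\PP^1\setminus B$. Put $\cM_y=\cF\otimes V$, and let $j$ be the inclusion of $\PP^1\setminus(Z\cup B)$ in $\PP^1$. The inertia groups over $B$ generate $G$ and act trivially on $\cF$, so the geometric fundamental group of $\PP^1\setminus(Z\cup B)$ surjects onto $\Gamma\times G$. Define
\[P_y=H^1\big(\PP^1_{\overline\FF_q},\,j_*(\cM_y/\ell)\big).\]
All the ramification is tame, so these groups are the stalks of a lisse sheaf $P$ on $\Hur_n^\circ$. For $y\in\Hur_n^\circ(\FF_q)$, we view $P_y$ as an $\FF_\ell[T]$-module with $T$ acting as Frobenius.

Set $\mu=q^{\omega+1}$. If $\rho$ is self-dual, then $\cM_y$ has a perfect pairing with values in $\ZZ_\ell(-\omega)$. Cup product gives a perfect pairing of the opposite symmetry on $P_y$, and
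\begin{equation}\label{eq:sim}
\langle Tx,Tx'\rangle=\mu\langle x,x'\rangle.
\end{equation}
We say that $\rho$ is \emph{signed} if it is self-dual and the pairing on $P_y$ is symmetric. This means that $\rho$ is symplectic if $\omega=0$, and orthogonal if $\omega=1$.

Let $r_y$ be the order of vanishing of the $L$-function of $\cM_y$ at the central point. Call $y$ \emph{exceptional for $\rho$} if $\rho$ is signed and $r_y\geq2$, or if $\rho$ is not signed and $r_y\geq1$. For signed $\rho$ the root number is $(-1)^{r_y}$. Hence \eqref{eq:artin}, respectively \eqref{eq:twist}, holds for $\rho$ unless $y$ is exceptional.

Let $f\in\FF_\ell[T]$ be the minimal polynomial of the reduction of $\sqrt\mu$, and put $\kappa=\FF_\ell[T]/(f)$. Thus $f$ divides the separable polynomial $T^2-\mu$.

\begin{lemma}\label{lem:reduce}
The characteristic polynomial of $T$ on $P_y$ is divisible by $f^{r_y}$.
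\end{lemma}

\begin{proof}
The map $j_*\cM_y\to j_*(\cM_y/\ell)$ is surjective. At points of $B$ this is because $\ell\nmid|G|$, and at points of $Z$ it is because $\ell$ is prime to the orders of the component groups. The groups $H^0$ and $H^2$ of $j_*(\cM_y/\ell)$ vanish, since $M^G=M_G=0$. Hence $H^1(\PP^1_{\overline\FF_q},j_*\cM_y)$ is a free $\ZZ_\ell$-module with reduction $P_y$, and the other cohomology groups vanish. By Grothendieck's formula for the $L$-function, $\sqrt\mu$ is an eigenvalue of Frobenius on this module with algebraic multiplicity $r_y$.
\end{proof}

Let $S$ be an $\FF_\ell[T,T^{-1}]$-module of dimension $r$, viewed as a sheaf on $\operatorname{Spec}\FF_q$. Let
\[\phi\colon X(S)\to\Hur_n^\circ\otimes\FF_q\]
be the finite \'etale cover parametrising linear injections of $S$ into $P$. Its $\FF_q$-points over $y$ are the injections of $\FF_\ell[T]$-modules $S\to P_y$, and $\Aut S$ acts freely on these. Over $\overline\FF_q$, the scheme $X(S)$ is the space $X_r$ of linearly independent $r$-tuples in $P$.

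If $\rho$ is self-dual, let $\cB_r$ be the set of bilinear forms on $\FF_\ell^r$ with the same symmetry as the cup product. Otherwise put $\cB_r=\{0\}$. Restricting the cup product gives a locally constant \emph{Gram map} $X_r\to\cB_r$. By \eqref{eq:sim}, it sends $X(S)(\FF_q)$ into
\[\cB(S)=\{b\in\cB_r: b(Tx,Tx')=\mu\, b(x,x')\text{ for all }x,x'\in S\}.\]

\begin{proposition}\label{prop:fail}
Put $\mathcal S=\{\kappa^2,\ \FF_\ell[T]/(f^2)\}$ if $\rho$ is signed, and $\mathcal S=\{\kappa\}$ otherwise. Every exceptional point lies in $\phi(X(S)(\FF_q))$ for some $S\in\mathcal S$, and
\[\sum_{S\in\mathcal S}\frac{|\cB(S)|}{|\Aut S|}\leq\frac3{\ell-1}.\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:reduce}, the $f$-primary part of $P_y$ has length at least $r_y$. The set $\mathcal S$ consists of all $f$-primary modules of length $2$, respectively $1$. This gives the first assertion.

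Write $Q=|\kappa|\geq\ell$. On a $\kappa$-vector space we have $T^2=\mu$, so $T$ is self-adjoint for every $b\in\cB(S)$. Such a form is therefore the trace of a $\kappa$-bilinear form with the same symmetry. If $\rho$ is not signed, it follows that $\cB(\kappa)=\{0\}$, and the sum is $1/(Q-1)$. If $\rho$ is signed, then $\kappa^2$ contributes
\[\frac{Q^3}{(Q^2-1)(Q^2-Q)}\leq\frac2{Q-1}.\]

It remains to consider the ring $S=\FF_\ell[T]/(f^2)$. It has an involution $*$ with $T^*=\mu/T$. This involution is trivial on the residue field and acts by $-1$ on the maximal ideal, which is generated by $T-\mu/T$. The elements of $\cB(S)$ are the forms $\lambda(x^*x')$, where $\lambda\colon S\to\FF_\ell$ is linear and $*$-invariant. There are $Q$ of them. As $|\Aut S|=Q(Q-1)$, this module contributes $1/(Q-1)$.
\end{proof}

\section{Point counts on Hurwitz spaces with fixed branch points}\label{sec:count}

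Let $\Delta$ be a finite group and let $Z=\{z_1,\dots,z_k\}\subset\CC$. Let $Y_n(\Delta,Z)$ be the covering space of $\Conf_n(\CC\setminus Z)$ whose fibre over $B$ is $\Hom(\pi_1(\PP^1(\CC)\setminus(Z\cup B),\infty),\Delta)$. After choosing standard generators, the fibre is the set of tuples
\[(a_1,\dots,a_k;\,g_1,\dots,g_n)\in\Delta^{k+n}\]
with product $1$. The group $\pi_1(\Conf_n(\CC\setminus Z))$ consists of the braids that preserve the first $k$ positions and become trivial when the last $n$ strands are deleted. It acts by \eqref{eq:moves}.

\begin{proposition}\label{prop:betti}
There is a $C=C(\Delta,k)\geq 1$ such that $b_i(Y_0)\leq C^{i+1}$ for all $i$, all $n$ and every component $Y_0$ of $Y_n(\Delta,Z)$.
\end{proposition}

\begin{proof}
Put $\Delta^+=\Delta\times(\ZZ/2\ZZ)^k$. Take a tuple in $Y_0$, and replace $a_j$ by $(a_j,e_j)$ and $g_i$ by $(g_i,0)$. The $B_{k+n}$-orbit of the new tuple defines a connected covering space $Y$ of $\Conf_{k+n}(\CC)$. It is a component of some $\CHur_\nu$ for a subgroup of $\Delta^+$. By \eqref{eq:betti}, $b_i(Y)\leq C_1^{i+1}$ with $C_1=C_1(\Delta,k)$.

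The coordinates $e_j$ distinguish $k$ of the branch points. Let $Y^j\subset Y$ be the locus where the first $j$ of these are $z_1,\dots,z_j$. Then $Y_0$ is a component of $Y^k$, and the position of the next point gives a fibre bundle
\[Y^{j+1}\longrightarrow Y^j\longrightarrow\CC\setminus\{z_1,\dots,z_j\}\qquad(0\leq j<k).\]
For $j=0$ the base is contractible, so $b_i(Y^1)=b_i(Y)$.

For $j=1$, note that a full rotation of the plane conjugates a tuple by its product, which is central in $\Delta^+$. The scaling action of $\CC^\times$ about $z_1$ therefore lifts to $Y^1$. Hence $Y^1\cong\CC^\times\times Y^2$ and $b_i(Y^2)\leq b_i(Y^1)$.

For $j\geq2$, the base is homotopy equivalent to a graph of Euler characteristic $1-j$. Let $\mathcal H^i$ be the local system on it with fibre $H^i(Y^{j+1},\QQ)$. The Leray spectral sequence embeds $H^1(\mathcal H^i)$ in $H^{i+1}(Y^j,\QQ)$, so
\[b_{i+1}(Y^j)\geq\dim H^1(\mathcal H^i)\geq(j-1)\,b_i(Y^{j+1})\geq b_i(Y^{j+1}).\]
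Together these inequalities give $b_i(Y^k)\leq C_1^{i+k+1}$.
\end{proof}

We now return to characteristic $p$. Let $\cO$ be the ring of Witt vectors of $\overline\FF_q$. Lift $Z$ to $k$ disjoint sections of $\Aff^1_\cO$, still denoted by $Z$, and embed $\cO$ in $\CC$. We say that a finite \'etale cover of $\Conf_n(\Aff^1\setminus Z)_{\overline\FF_q}$ is \emph{$\Delta$-dominated} if it extends to a finite \'etale cover over $\cO$, each of whose complex components is covered by a component of $Y_n(\Delta,Z)$.

\begin{proposition}\label{prop:count}
Let $X$ be a variety over $\FF_q$ such that $X_{\overline\FF_q}$ is a component of a $\Delta$-dominated cover. If $C=C(\Delta,k)$ and $q\geq4C^2$, then
\[\big||X(\FF_q)|-q^n\big|\leq2C^2q^{n-1/2}.\]
\end{proposition}

\begin{proof}
The ordered configuration space of $\Aff^1_\cO\setminus Z$ is the complement of a relative normal crossings divisor in a smooth proper $\cO$-scheme. Its finite \'etale covers are tame along the boundary, because $\cO$ has characteristic zero. Their geometric special and generic fibres therefore have the same cohomology; see \cite[XIII]{SGA1} and \cite[Proposition~7.7]{EVW}. Taking $S_n$-invariants, the same holds for covers of the unordered space. In particular the components of the two fibres correspond, and have the same Betti numbers.

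Betti numbers do not decrease on passing to a finite covering space, so Proposition~\ref{prop:betti} gives $b_i(X_{\overline\FF_q})\leq C^{i+1}$. As $X$ is smooth and geometrically connected of dimension $n$, the trace formula, Poincar\'e duality and Deligne's bounds \cite{Del} give
\[\big||X(\FF_q)|-q^n\big|\leq\sum_{i\geq1}C^{i+1}q^{n-i/2}\leq2C^2q^{n-1/2}.\qedhere\]
\end{proof}

The scheme $\Hur_n$ is $G$-dominated, with $Z=\emptyset$. So is $\Hur_n^\circ$, with all $a_j=1$. To treat $X_r$, put
\[W=M^r,\qquad \Delta=W\rtimes(\Gamma\times G).\]
The tame sheaf $\cF/\ell$ extends to $\PP^1_\cO\setminus Z$, with geometric monodromy group $\Gamma$ on both fibres \cite[XIII]{SGA1}. Let $\gamma_1,\dots,\gamma_k\in\Gamma$ be its local monodromies over $\CC$. They generate $\Gamma$ and have product $1$. Call a tuple $(a;g)\in\Delta^{k+n}$ with product $1$ \emph{admissible} if it generates $\Delta$, each $a_j$ is $W$-conjugate to $\gamma_j$, and each $g_i$ is $W$-conjugate to an element $\bar g_i\in G\setminus\{1\}$.

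\begin{lemma}\label{lem:tuples}
The cover $X_r$ extends to $\cO$. Its complex fibre is covered by the union of the components of $Y_n(\Delta,Z)$ formed by admissible tuples, compatibly with the map $(a;g)\mapsto\bar g$ to $\Hur_n^\circ$. In particular, $X_r$ is $\Delta$-dominated.
\end{lemma}

\begin{proof}
The construction of $P$ makes sense over $\cO$, and by tameness it gives a lisse sheaf whose formation commutes with base change. Over $\CC$, write $\pi$ for the fundamental group of the complement of $Z\cup B$. Then $P_y^r$ is the group of classes in $H^1(\pi,W)$ that vanish on every inertia group. Cocycles correspond to lifts $\pi\to\Delta$ of the surjection $\pi\to\Gamma\times G$. The local conditions say that $a_j$ and $g_i$ are $W$-conjugate to their images in $\Gamma\times G$.

It remains to show that a lift is surjective if and only if its $r$ coordinates are independent in $H^1(\pi,M)$. If the image is a proper subgroup, then it meets $W$ in a proper submodule. Since $M$ is absolutely irreducible, this submodule is killed by a non-zero linear combination $W\to M$ of the coordinates. The corresponding cocycle factors through $\Gamma\times G$. It is then a coboundary, because $\ell\nmid|G|$ and $M^G=0$ imply $H^1(\Gamma\times G,M)=0$. Conversely, if a non-zero linear combination is a coboundary, then the lift does not surject onto the corresponding quotient $M\rtimes(\Gamma\times G)$.
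\end{proof}

\section{Connected components of the decorated spaces}\label{sec:comp}

For a geometric component $H$ of $\Hur_n$, put $H^\circ=H\cap\Hur_n^\circ$. This is a dense open subset of $H$, so it is connected. The aim of this section is the following result.

\begin{theorem}\label{thm:comp}
There is an $R$, depending only on $G,\Gamma,M,k$ and $r$, with the following property. If $H$ is $R$-large, then the Gram map is a bijection from the set of geometric components of $X_r$ over $H^\circ$ to $\cB_r$.
\end{theorem}

Let $c\subset G$ be the union of the classes occurring in $H$. There are finitely many possibilities for $c$, so we may fix it. Put $N=W\rtimes G$, and let $\hat c\subset N$ be the set of $W$-conjugates of elements of $c$. This set is stable under conjugation by $\Delta$, and it generates $N$ because $W_G=0$. The $N$-classes in $\hat c$ correspond bijectively to the $G$-classes in $c$.

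The projection $U(N,\hat c)\to U(G,c)$ is split by the inclusion $c\subset\hat c$. Let $\widetilde W$ be its kernel. We have a central extension
\[1\to D\to\widetilde W\to W\to1,\]
and $D$ is central in $U(N,\hat c)$. The group $\Gamma$ acts on all these groups through its action on $\hat c$.

\begin{lemma}\label{lem:D}
The group $D$ is finite, and $|D_\Gamma|\leq|\cB_r|$.
\end{lemma}

\begin{proof}
The group $U(G,c)$ acts on $\widetilde W$ by conjugation, and this action factors through $G$. As a normal subgroup, $\widetilde W$ is generated by the elements
\[[wgw^{-1}][g]^{-1}=\tilde w[g]\tilde w^{-1}[g]^{-1},\]
where $g\in c$ and $\tilde w\in\widetilde W$ lifts $w\in W$. Hence $(\widetilde W^{\rm ab})_G=0$. In the exact sequence
\[H_1(G,W)\to D/[\widetilde W,\widetilde W]\to(\widetilde W^{\rm ab})_G,\]
the first term also vanishes, as $\ell\nmid|G|$. So $D=[\widetilde W,\widetilde W]$.

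The commutator therefore defines a surjection $\bigwedge^2W\to D$, which is $G$-invariant and $\Gamma$-equivariant. Consequently $|D_\Gamma|$ is at most the number of $(\Gamma\times G)$-invariant alternating forms on $W=M\otimes\FF_\ell^r$. If $\rho$ is not self-dual, only the zero form is invariant. Otherwise, by Schur's lemma, the invariant alternating forms are the tensor products of the pairing on $M$ with the forms of opposite symmetry on $\FF_\ell^r$. In both cases there are $|\cB_r|$ of them.
\end{proof}

We use two kinds of moves on tuples $(a;g)$. The first is familiar from the proof of the Conway--Parker theorem in \cite[Appendix]{FV}. By a \emph{block} we mean a string of consecutive entries of $g$ with product $1$. We call two tuples \emph{equivalent} if they lie in the same component of $Y_n(\Delta,Z)$.

\begin{lemma}\label{lem:moves}
The following operations preserve the equivalence class of a tuple.
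\begin{enumerate}
\item Moving a block to another position in $g$, or conjugating it by an element of the group generated by the entries of $(a;g)$ outside it. All other entries are unchanged.
\item Replacing $a_j$ by $h^{-1}a_jh$, where $h=(a_{j+1}\cdots a_k)g_1(a_{j+1}\cdots a_k)^{-1}$, and $g_1$ by a suitable conjugate. All other entries are unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta$ is a block and $x$ is an entry, then iterating the two moves \eqref{eq:moves} gives $(x,\beta)\mapsto(x\beta x^{-1},x)$ and $(x,\beta)\mapsto(\beta,x)$. The second of these and its inverse carry $\beta$ to any position without changing anything. Using the first one once along the way conjugates $\beta$ by a chosen entry. This proves (1).

For (2), move $g_1$ to the left past $a_k,\dots,a_{j+1}$ by the first move in \eqref{eq:moves}. This turns it into $h$. Move it past $a_j$ by the second move. Finally, return it to its original position by moves $(x,a)\mapsto(a,a^{-1}xa)$.

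In both cases no two of the $a$-strands cross, so the braid lies in $\pi_1(\Conf_n(\CC\setminus Z))$.
\end{proof}

Call an admissible tuple \emph{normalised} if $a_j=\gamma_j$ for all $j$ and the $g_i$ generate $N$. In this case $g_1\cdots g_n=1$. Put $e=|N|$. Let $\Omega$ be a concatenation of the constant blocks $(x,\dots,x)$ of length $e$, one for each $x\in\hat c$.

\begin{lemma}\label{lem:normalise}
If $R$ is large enough, every admissible tuple over $H^\circ$ is equivalent to a normalised one.
\end{lemma}

\begin{proof}
Put $R_1=k|N|+1$. We first arrange that $g$ begins with $R_1$ copies of $\Omega$. Let $\hat c_0$ be a conjugacy class in $\hat c$. If $R>eR_1|N|^2$, then some $x\in\hat c_0$ occurs more than $eR_1|\hat c_0|$ times in $g$. Bring $eR_1|\hat c_0|$ of its occurrences to the front by the second move in \eqref{eq:moves}. The other entries are conjugated by powers of $x$, and $x$ still occurs among them. Together with the $a_j$, they therefore still generate $\Delta$. By Lemma~\ref{lem:moves}(1), we can turn the entries at the front into $R_1$ constant blocks of length $e$ for each element of $\hat c_0$. Set these aside, repeat with the other classes, and reorder the blocks.

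As long as an intact copy of $\Omega$ remains, we can bring any element of $\hat c$ to the position of $g_1$. By Lemma~\ref{lem:moves}(2), we can then conjugate any one $a_j$ by any element of $\hat c$, at the cost of that copy of $\Omega$. Every element of $W$ is a product of at most $|N|$ elements of $\hat c$. So after at most $k|N|$ steps we have $a_j=\gamma_j$ for all $j$. A copy of $\Omega$ is left, so the $g_i$ generate $N$.
\end{proof}

\begin{proposition}\label{prop:orbits}
If $R$ is large enough, the admissible tuples over $H^\circ$ form at most $|D_\Gamma|$ equivalence classes.
\end{proposition}

\begin{proof}
For a normalised tuple, let $u\in U(N,\hat c)$ be the lifting invariant of $g$. Its image in $N$ is $1$, and its image in $U(G,c)$ is the lifting invariant of $H$. So $u$ lies in a fixed coset of $D$. By Theorem~\ref{thm:CP}, $u$ determines the equivalence class. By Lemma~\ref{lem:normalise}, it is now enough to show, for $\gamma\in\Gamma$ and $z\in D$, that the tuple is equivalent to a normalised one with invariant $u\,\gamma(z)z^{-1}$.

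Each $[x]^e$ is central, so the lifting invariant $[\Omega]$ of $\Omega$ is central and fixed by $\Gamma$. Moreover, $[x]^{-1}[\Omega]$ is a positive word in the generators. Since $D$ is finite, there is an $R_2$ such that, for every $z\in D$, the element $z[\Omega]^{R_2}$ is the lifting invariant of a tuple $\beta_z$. This tuple has product $1$.

If $R\geq R_0(N,\hat c)+eR_2|N|$, then Theorem~\ref{thm:CP} provides a tuple $g'$ generating $N$ with invariant $u(z[\Omega]^{R_2})^{-1}$. It also shows that $g$ is in the $B_n$-orbit of $(\beta_z,g')$. The entries $a_j=\gamma_j$ generate $\Gamma$, so by Lemma~\ref{lem:moves}(1) we may conjugate the block $\beta_z$ by $\gamma$. The result is normalised and has invariant $u\,\gamma(z)z^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
By Lemma~\ref{lem:tuples}, Proposition~\ref{prop:orbits} and Lemma~\ref{lem:D}, the space $X_r$ has at most $|\cB_r|$ components over $H^\circ$ in characteristic zero. The same holds over $\overline\FF_q$, by the comparison in the proof of Proposition~\ref{prop:count}. It remains to show that the Gram map is surjective.

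Some class in $c$ acts non-trivially on $V/\ell$. The Euler characteristic formula therefore gives $\dim P_y\geq R-2\dim M$, and we may assume that this is at least $2r+2$. If $\rho$ is not self-dual, there is nothing more to prove. Otherwise $P_y$ contains an orthogonal sum of $r$ hyperbolic planes, with standard basis $v_1,\dots,v_r,v'_1,\dots,v'_r$. The tuples $(v_i+\sum_j t_{ij}v'_j)_i$ are linearly independent. As the $t_{ij}\in\FF_\ell$ vary, their Gram matrices run through $\cB_r$, since $\ell$ is odd.
\end{proof}

\section{Proofs of Theorems~\ref{thm:artin} and~\ref{thm:twist}}\label{sec:proof}

We first work on a single component.

\begin{theorem}\label{thm:bound}
There are $R$ and $q_1$, depending only on $G$ and $\ell$ (and on $A$ and $Z$ if $\omega=1$), with the following property. Let $q\geq q_1$, and let $H$ be an $R$-large geometric component of $\Hur_n$ defined over $\FF_q$. For each $\rho$, the proportion of points of $H^\circ(\FF_q)$ that are exceptional for $\rho$ is at most $6/(\ell-1)$.
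\end{theorem}

\begin{proof}
The modules $S\in\mathcal S$ have dimension $r\leq4$. Choose $R$ so that Theorem~\ref{thm:comp} applies for all $\rho$ and all $r\leq4$. Only finitely many groups $\Delta$ arise. By Proposition~\ref{prop:count} and Lemma~\ref{lem:tuples}, we can choose $q_1$ so that $H^\circ$, and every geometric component of $X(S)$ defined over $\FF_q$, has between $\frac23q^n$ and $\frac43q^n$ rational points.

By Theorem~\ref{thm:comp}, at most $|\cB(S)|$ geometric components of $X(S)$ over $H^\circ$ contain a rational point. Every non-empty fibre of $X(S)(\FF_q)\to\Hur_n^\circ(\FF_q)$ has at least $|\Aut S|$ elements. Therefore
\[\frac{|\phi(X(S)(\FF_q))\cap H^\circ(\FF_q)|}{|H^\circ(\FF_q)|}\leq\frac{2\,|\cB(S)|}{|\Aut S|}.\]
Now apply Proposition~\ref{prop:fail}.
\end{proof}

We next consider the root numbers in Theorem~\ref{thm:twist}. Let $\rho$ be orthogonal and put $\chi=\det\rho$. For $y\in\Hur_n^\circ(\FF_q)$, at every place one of $A$ and $\rho$ is unramified. The formula for the local constants of an unramified twist \cite[(3.4.6)]{Tate} gives
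\begin{equation}\label{eq:sign}
w(A_m,\rho)=w(A_m)^{\dim\rho}\,w(\rho)^{2\dim A}\,\chi(\mathfrak n)=w(A_m)^{\dim\rho}\,\chi(\mathfrak n).
\end{equation}

\begin{lemma}\label{lem:sign}
Suppose that $\chi\neq1$ and that $\mathfrak n$ is not divisible by $2$. For every geometric component $H$ defined over $\FF_q$, the proportion of $y\in H^\circ(\FF_q)$ with $\chi(\mathfrak n)=1$ is $\frac12+O(q^{-1/2})$. The implied constant depends only on $G$ and $k$.
\end{lemma}

\begin{proof}
Here $|G|$ is even, so $q$ is odd. The character $\chi$ cuts out the field $\FF_q(t)(\sqrt{F_y})$, where $F_y$ is monic, squarefree and of even degree. Its roots are the branch points whose inertia is non-trivial under $\chi$. Write $\mathfrak n=\sum n_jz_j$ over $\overline\FF_q$. Then $\chi(\mathfrak n)=1$ if and only if $y$ lifts to a rational point of the \'etale double cover
\[H'\to H^\circ,\qquad \xi^2=\prod_jF_y(z_j)^{n_j}.\]

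This cover extends to $\cO$. Over $\CC$, moving one root of $F_y$ once around $z_j$ gives a loop in $H^\circ$ that multiplies $\xi$ by $(-1)^{n_j}$. Some $n_j$ is odd, so $H'$ is geometrically connected.

Let $D_8$ be the dihedral group of order $8$, generated by involutions $\sigma$ and $\tau$. Take a tuple $\bar g$ belonging to $H$. Define a tuple in $G\times D_8$ by $a_j=(1,\sigma)$, with $g_i=(\bar g_i,\tau)$ if $\chi(\bar g_i)=-1$ and $g_i=(\bar g_i,1)$ otherwise. Its product is $1$, because $k$ and $\deg F_y$ are even. A braid fixes $a_j$ exactly when the total winding number of the roots of $F_y$ around $z_j$ is even. The corresponding component of $Y_n(G\times D_8,Z)$ therefore covers $H'$. Now apply Proposition~\ref{prop:count} to $H'$ and to $H^\circ$.
\end{proof}

It remains to show that the points we have ignored are rare.

\begin{lemma}\label{lem:rare}
Let $q$ be sufficiently large in terms of $G$ and $k$.
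\begin{enumerate}
\item For every geometric component $H$ defined over $\FF_q$, the proportion of points of $H(\FF_q)$ outside $H^\circ$ is $O(q^{-1/2})$, with an implied constant depending only on $G$ and $k$.
\item For fixed $q$ and $R$, the proportion of $\cE_q(G,n)$ lying on components that are not $R$-large tends to $0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Proposition~\ref{prop:count} to $H$ and to $H^\circ$.

For (2), Propositions~\ref{prop:LWZ} and~\ref{prop:count} give $|\cE_q(G,n)|\gg_q n^{d-1}q^n$. Consider the multiplicity vectors with sum $n'$ that are invariant under $g\mapsto g^q$ and have an entry less than $R$. There are $O_R((n')^{d-2})$ of them. By \eqref{eq:betti} with $i=0$, each belongs to a bounded number of components, and each component has $O(q^{n'})$ rational points. Summing over $n'\leq n$ gives $O_R(n^{d-2}q^n)$ points.
\end{proof}

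\begin{proof}[Proof of Theorem~\ref{thm:artin}]
Choose two odd primes $\ell\equiv1\pmod{|G|}$ with $6|G|/(\ell-1)\leq\epsilon$. Take $q_0$ large enough for Lemma~\ref{lem:rare}, and for Theorem~\ref{thm:bound} with either prime. Given $q\geq q_0$, use one of the two primes that is different from $p$. Here $H^\circ=H$, and there are fewer than $|G|$ choices of $\rho$. So on every $R$-large component defined over $\FF_q$, the proportion of extensions that are not minimal is at most $\epsilon$. By Lemma~\ref{lem:rare}(2), the other components do not affect $\delta_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Choose $\ell$ as in Section~\ref{sec:fail}, with $6|G|/(\ell-1)\leq\epsilon/2$. The constants in Theorem~\ref{thm:bound} and Lemmas~\ref{lem:sign} and~\ref{lem:rare}(1) do not depend on $m$. For large $m$, Lemma~\ref{lem:rare} shows that the extensions lying outside $\Hur_n^\circ$, or on components that are not $R$-large, have upper density at most $\epsilon/2$. Applying Theorem~\ref{thm:bound} to the remaining extensions proves (1).

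Part (2) follows in the same way from \eqref{eq:sign} and Lemma~\ref{lem:sign}, on noting that $\chi(\mathfrak n)=1$ whenever $\chi=1$ or $\mathfrak n$ is divisible by $2$.
\end{proof}

\end{document}
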